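# Sublevel set inequalities without auxiliary hypotheses, for any number of terms

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $B\subset\mathbb R^D$ be a closed ball. Let $a_j,\varphi_j$, $1\le j\le n$, be real analytic on a connected neighborhood of $B$. For measurable functions $f_j$ put
$$S(f,\varepsilon)=\Big\{x\in B:\ \Big|\sum_j a_j(x)f_j(\varphi_j x)\Big|<\varepsilon,\ \ \max_j|f_j(\varphi_jx)|\ge1\Big\}.$$
The following is Christ's *main hypothesis*. It is necessary for $\sup_f|S(f,\varepsilon)|\to0$.

**(H)** Every analytic solution of $\sum_j a_j\cdot(f_j\circ\varphi_j)=0$ on a nonempty open subset of $B$ is zero.

When $D=2$, call the nonconstant scalar functions $\varphi_j$ a *web* if $d\varphi_i\wedge d\varphi_j\not\equiv0$ for $i\neq j$. A web has *rank zero* if every local analytic solution of $\sum_j U_j\circ\varphi_j=0$ is locally constant. This is the generic case [3].

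### Previous results

Christ [1] proved $|S(f,\varepsilon)|\le C\varepsilon^\tau$ for 3-webs, assuming (H) and an auxiliary hypothesis that he believed superfluous. Special cases appear in [2]. For linear maps $\mathbb R^2\to\mathbb R$ and any $n$, he proved the same bound assuming (H) for a large family of associated equations. He conjectured that (H) alone suffices.

The related multilinear smoothing inequality is known for rank zero 3-webs [2]. It is known for rank zero 4-webs under transversality and three auxiliary hypotheses [3], and it then gives a four-term sublevel bound with constant coefficients. Power smoothing for all $n$ is known for polynomial progressions [4, 5]. I know of no smoothing result for general webs with $n\geq5$, and of no variable coefficient sublevel bound for general webs with $n\ge4$.

### New results

**Theorem A.** Let $(\varphi_j)$ be a web, assume (H), and let $0<\varepsilon<1/100$.

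1. If $n=3$, then $|S(f,\varepsilon)|\le C\varepsilon^{\tau}$.
2. If $n$ is arbitrary and the web has rank zero, then
$$|S(f,\varepsilon)|\le C\varepsilon^{\,\tau/(\log\log(1/\varepsilon))^{C}}.$$

**Theorem B.** Let $D$ and $n$ be arbitrary. Let $\varphi_j:\mathbb R^D\to\mathbb R^{d_j}$ be linear surjections, let the $a_j$ be matrix valued, and let the $f_j$ be vector valued. Then (H) implies $|S(f,\varepsilon)|\le C\varepsilon^\tau$.

**Theorem C.** Let $(\varphi_j)$ be a rank zero $n$-web and let $\psi$ be Lipschitz. Suppose $|g_j|\le1$ and $\widehat{g_1}$ vanishes on $(-\lambda,\lambda)$, where $\lambda>100$. Then
$$\Big|\int_B\psi\prod_j g_j\circ\varphi_j\Big|\le\begin{cases}C\lambda^{-\tau},&n\le4,\\ C\lambda^{-\tau/(\log\log\lambda)^C},&n\ge5.\end{cases}$$

In all three theorems $C$ and $\tau>0$ depend only on the data.

Theorem A(1) and Theorem B settle the two conjectures of [1] just mentioned. Theorem C removes the auxiliary hypotheses of [3] and extends its smoothing estimate to every $n$.

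The case excluded in [1] is a natural one. If $\sum_{j\le3}a_j\,d\varphi_j=0$, the auxiliary hypothesis always fails, while (H) says only that the web has no infinitesimal automorphism.

I do not know whether the $\log\log$ losses can be removed. Nonlinear webs of positive rank with $n\ge4$ are not covered.

### Method

For rank zero webs we prove sublevel and smoothing estimates by a joint induction on $n$. The main new step is Lemma 5, which shows that approximately additive solutions are affine.

Differencing along leaves, the use of closed circuits of leaves, and the stationary-phase equation in §4 come from [1–3]. Taking quotients of differences, as in §5, is a device from sum-product theory [9].

## 2. Conventions and tools

Let $N$ be a large parameter. The symbol $N^*$ stands for $N^C$ in the *power regime* and for $N^{(\log\log N)^C}$ in the *general regime*. The constant $C$ depends only on the data and may change at each occurrence. In a hypothesis such as $\delta\le1/N^*$, it is taken sufficiently large. Thus $(N^*)^*=N^*$. In the general regime we also have $(N^*)^{C\log\log N}=N^*$.

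We write $X\lessapprox Y$ or $X=O^*(Y)$ for $|X|\le N^*Y$. A set is *large* if its measure is at least $1/N^*$. Inside a specified small interval or square we use normalized measure. To *refine* is to pass to a large subset.

We may assume that all functions are Borel. The terms $\delta$-interval and $\delta$-square refer to the dyadic grid.

The bounds in Theorems A and B follow from this statement in the appropriate regime.

**(T)** For all $f$ and $\eta>0$, the set where $|\sum a_jf_j\circ\varphi_j|\le\eta$ and $\max_j|f_j\circ\varphi_j|\ge N^*\eta$ has measure at most $1/N$.

To prove (T), it suffices to exclude, for some $\varepsilon=1/N^*$, a set $E\subset B$ with
$$|E|\ge1/N,\qquad 1\le\max_j|f_j\circ\varphi_j|\le2\ \text{ and }\ \Big|\sum a_jf_j\circ\varphi_j\Big|\le\varepsilon\ \text{ on }E.\tag{1}$$
Indeed, apply this to the $k$-th dyadic range of $\max_j|f_j\circ\varphi_j|$, with $2k^2N$ in place of $N$, and use $(2k^2N)^*\le2^kN^*$.

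A union bound over $M^n$ selections gives the following consequence of (T).

**(T′)** Attach measurably to each $j$ and $y$ a list of at most $M$ numbers, and fix $\eta>0$. Outside a set of $x$ of measure $1/M$, every choice of $v_j$ from the lists at $\varphi_j(x)$ with $|\sum a_j(x)v_j|\le\eta$ satisfies $\max_j|v_j|\le M^*\eta$.

Both (H) and rank zero persist when an index is deleted. We use four standard facts.

**(F1)** If $\Delta\not\equiv0$ is analytic near $B$, then $|\{x\in B:|\Delta(x)|\le\theta\}|\le C\theta^c$.

**(F2) Remez inequality** [8]. A polynomial of bounded degree that is bounded by $\omega$ on a fraction $\theta$ of a ball is $O(\theta^{-C}\omega)$ on the ball. This has two consequences.

* Suppose that on a ball of radius $C\delta$ the derivatives of $G$ of order $m+1$ are $O^*(\omega\delta^{-m-1})$, and that $G\lessapprox\omega$ on a large subset. Taylor's theorem then gives $\partial^\alpha G\lessapprox\omega\delta^{-|\alpha|}$ for $|\alpha|\le m$.
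* *List bound.* Suppose each polynomial in a family of bounded degree approximates one fixed function to within $\omega$ on a fraction $\theta$ of an interval. Then every member is within $O(\theta^{-C}\omega)$ of one of at most $2/\theta$ members. To see this, take a maximal subfamily whose sets of approximation overlap pairwise in fraction at most $\theta^2/4$.

For a web, let $V_j=(\partial_2\varphi_j,-\partial_1\varphi_j)$. Its flow preserves area and $\varphi_j$. A *$\delta$-cell* is the intersection of a $\delta$-square with $\bigcap_j\varphi_j^{-1}(I_j)$, where the $I_j$ are $\delta$-intervals.

**(F3)** Let $V$ be one of the $V_j$. For $x\in E$ put
$$S_x=\{s\in[-1,1]:\ e^{\delta sV}x\text{ lies in }E\text{ and in the }\delta\text{-cell of }x\}.$$
Then $|\{x\in E:|S_x|<\theta\}|\le C\theta$. Indeed, an arc $\{e^{\delta sV}z:0\le s\le1\}$ meets $O(1)$ cells. In each cell the exceptional points have parameter measure at most $\theta$. Now integrate in $z$.

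**(F4)** [7, Chapters 2 and 6]. If $|X+Y|\le M|Y|$, for counting or Lebesgue measure, then $X$ is covered by $M$ translates of $Y-Y$.

Also, let $\mathcal A,\mathcal A'$ be subsets of an abelian group of size at most $ML$, where $M\ge2$. Suppose at least $L^2/M$ pairs in $\mathcal A\times\mathcal A'$ have their difference in a set of size $ML$. The Balog–Szemerédi–Gowers and Plünnecke–Ruzsa theorems give $\mathcal A_0\subset\mathcal A$ with $|\mathcal A_0|\ge L/M^C$ and $|3\mathcal A_0-3\mathcal A_0|\le M^CL$.

**Lemma 1.** Let $\mathcal V_j=\{V_j\}$ for a web, and let $\mathcal V_j$ be a basis of $\ker\varphi_j$ in the linear case. Under (H), there are an integer $m\ge n$ and an analytic $\Delta_0\not\equiv0$ such that, pointwise on $B$ and for all smooth $F=(F_j)$,
$$|\Delta_0|\,|F|\le C\sum_{|\alpha|<m}\Big(\Big|\partial^\alpha\sum_ja_jF_j\Big|+\sum_j\sum_{V\in\mathcal V_j}|\partial^\alpha VF_j|\Big).$$
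In the linear case, only derivatives tangent to $\mathcal K=\sum_j\ker\varphi_j$ are needed.

*Proof.* Let $\mathbb F$ be the field of quotients of functions analytic near $B$. We use the Riquier–Janet theorem [6]. A finite homogeneous linear differential system over $\mathbb F$ is equivalent, by differentiations and $\mathbb F$-linear combinations, to a passive orthonomic system. Modulo that system, every derivative of the unknowns (including those of order zero) is an $\mathbb F$-linear combination of the *parametric* derivatives. At a generic point, any finitely supported assignment of values to the parametric derivatives is attained by an analytic solution.

Apply this to the system $\sum a_jF_j=0$, $VF_j=0$ for $V\in\mathcal V_j$. Near a generic point its solutions have the form $F_j=f_j\circ\varphi_j$. By (H), there are therefore no parametric derivatives. So $F$ is obtained from the equations by applying differential operators over $\mathbb F$. Clear denominators.

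In the linear case the equations involve only derivatives tangent to $\mathcal K$. Every operator is uniquely a sum $\sum_\beta\partial_\perp^\beta\circ L_\beta$ with each $L_\beta$ tangential. Keep the $\beta=0$ part of the identity. ∎

Fix this $m$. For a web put
$$\Delta=\Delta_0\prod_ja_j\prod_{i\ne j}V_i\varphi_j.$$
By (F1), we may assume $|\Delta|\ge N^{-C}$ on any set of measure at least $1/N$, after discarding at most half of it. Within distance $1/N^*$ of any point of that set, any two of the $\varphi_j$ are coordinates with distortion $O^*(1)$. In particular, $\varphi_j$ pushes area on that set forward to a density $O^*(1)$.

## 3. Linear maps and flat webs

*Proof of Theorem B.* Work in the power regime and induct on $n$, the case $n=0$ being vacuous. Suppose (1) holds, with $|\Delta_0|\ge1/N^*$ on $E$. Write $F=(f_j\circ\varphi_j)_j$ and $A=(a_1,\dots,a_n)$. List the vectors in $\bigcup_j\mathcal V_j$ as $e_1,\dots,e_r$. Let $\delta=1/N^*$, to be chosen last, and let $\varepsilon=\delta^{(r+1)(m+1)}$.

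Take nodes $s_{i,k}\in[0,\delta]$ for $0\le k\le m+1$, and form the grid
$$x_\alpha=x+\sum_is_{i,\alpha_i}e_i,\qquad\alpha\in\{0,\dots,m+1\}^r.$$
By repeated use of Hölder's inequality, the whole grid lies in $E$ for a large set of $(x,s/\delta)$. We may assume that the nodes are $\delta/N^*$-separated.

Let $F[\beta,\alpha]$ be the tensor divided difference on the nodes $s_{i,k}$ with $\beta_i\le k\le\alpha_i$. Put $F[\alpha]=F[0,\alpha]$. We claim that, after refining, $F[\alpha]\lessapprox1$ for every $\alpha$.

This holds for $\alpha=0$. Leibniz's rule gives
$$(AF)[\alpha]=A(x_\alpha)F[\alpha]+\sum_{\beta\le\alpha,\ \beta\neq\alpha}A[\beta,\alpha]F[\beta].$$
The left side is $O^*(\varepsilon\delta^{-|\alpha|})$. By induction on $|\alpha|$, we get $A(x_\alpha)F[\alpha]\lessapprox1$.

For fixed nodes, linearity makes $F_j[\alpha]$ a function of $\varphi_j(x_\alpha)$. If $\alpha_i>0$ and $e_i\in\ker\varphi_j$, this function is zero. So (T) for $n-1$ terms gives $F[\alpha]\lessapprox1$ outside a set whose measure is less than half that of our large set. This proves the claim.

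Put $t_i=s_{i,m+1}$. Newton's formula reads
$$F\Big(x+\sum_it_ie_i\Big)=\sum_\alpha F[\alpha]\prod_i\prod_{k<\alpha_i}(t_i-s_{i,k}).$$
Terms with some $\alpha_i=m+1$ are $O^*(\delta^{m+1})$. In the other terms, $F[\alpha]$ does not depend on $t$.

Fix $x$, the other nodes, and all the $t_i$ except those belonging to a basis of $\mathcal K$. We obtain a ball of radius $C\delta$ in a translate of $\mathcal K$, a large subset $Z\subset E$ of that ball, and a polynomial $P$ with coefficients $O^*(1)$, such that
$$F=P+O^*(\delta^{m+1})\quad\text{on }Z.$$

By (F2), the tangential derivatives of $AP$ of order at most $m$ are $O^*(\delta)$. For $e\in\mathcal V_j$, Cauchy–Schwarz gives a large set of pairs $(z,\sigma)$, at scale $\delta$, with $z,z+\sigma e\in Z$. For these pairs,
$$P_j(z+\sigma e)-P_j(z)\lessapprox\delta^{m+1}.$$
Applying (F2) in $(z,\sigma)$ gives $\partial^\alpha\partial_eP_j\lessapprox\delta$ for $|\alpha|<m$.

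Lemma 1 now gives $P\lessapprox\delta$ on $Z$. The implicit constants do not depend on $\delta$, so this contradicts (1). ∎

**Corollary 2.** Assume (H). Then (T) holds in the power regime for webs with $n\le2$, and for 3-webs that do not have rank zero.

*Proof.* The case $n=1$ is (F1). Otherwise, refine $E$ to lie in a square of side $1/N^*$ in the coordinates $(y_1,y_2)=(\varphi_1,\varphi_2)$. For $n=2$, both foliations now consist of parallel lines.

For $n=3$, put $\rho=V_3\varphi_2/V_3\varphi_1$. Applying $V_3$ to a nontrivial relation $\sum U_j\circ\varphi_j=0$ gives $\rho=-U_1'(y_1)/U_2'(y_2)$. Hence
$$\partial_{y_1}\partial_{y_2}\log|\rho|=0.\tag{2}$$
This meromorphic identity persists throughout $B$. On our square, with center $y^0$, we therefore have $\rho=-r_1(y_1)/r_2(y_2)$, where
$$r_1=\rho(y_1,y_2^0),\qquad r_2=-\rho(y^0)/\rho(y_1^0,y_2).$$
In the coordinates $z_i=\int r_i\,dy_i$, the three foliations are the level sets of $z_1$, $z_2$ and $z_1+z_2$. This also shows that (2) fails for every rank zero web.

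These coordinate changes and their inverses have derivatives $O^*(1)$ up to any fixed order. The proof of Theorem B thus applies in the new coordinates, with (T) for $n-1$ terms invoked in the original ones. ∎

## 4. From sublevel sets to smoothing

From now on, all webs have rank zero. Let $(\mathrm T_n)$ be the assertion that (T) holds for every such $n$-web and all coefficients satisfying (H). Let $\mathbb E_\delta$ denote averaging over $\delta$-intervals. Let $(\mathrm S_n)$ be the following assertion for every such $n$-web.

**$(\mathrm S_n)$** If $\delta\le1$, $\delta'\le\delta/N^*$, $|g_j|\le1$, and $w$ is constant on $\delta$-squares with $|w|\le1$, then
$$\Big|\int_Bw\Big(\prod_jg_j\circ\varphi_j-\prod_j(\mathbb E_{\delta'}g_j)\circ\varphi_j\Big)\Big|\le\frac1N.$$

**Proposition 3.** $(\mathrm S_1)$ holds. In either regime, $(\mathrm S_{n-1})$ and $(\mathrm T_{n-1})$ imply $(\mathrm S_n)$.

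*Proof.* Telescope over the martingale differences $\mathbb E_r-\mathbb E_{2r}$. At scale $r=2^{-k}\delta$, use the parameter $Ck^2N$. After relabeling, it suffices to prove
$$|J|\le1/N,\qquad J=\int_Bw\prod_jg_j\circ\varphi_j,$$
when $r\le\delta/N^*$, all the $g_j$ are constant on $r$-intervals, and $g_1$ has mean zero on $2r$-intervals. In particular, $g_1$ has a primitive that is $O(r)$.

For $n=1$, discard a set of measure $1/(2N)$ so that the rest consists of squares of side $\delta/N^*$ on which $|\nabla\varphi_1|\ge1/N^*$. Integration by parts on these squares gives a total of $O^*(r/\delta)$, which suffices.

Now let $n\ge2$. Put $V=V_n$ and $c_j=V\varphi_j$. The equation
$$\sum_{j<n}c_j\cdot(\xi_j\circ\varphi_j)=0\tag{3}$$
satisfies (H). Indeed, if $U_j'=\xi_j$, then (3) says that $\sum_{j<n}U_j\circ\varphi_j$ is locally a function of $\varphi_n$. Rank zero then forces $\xi_j=0$.

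Let $R=N^*$ be a power of two, chosen below. We assume $r\le\delta/R^*$. Put $G=\prod_{j<n}g_j\circ\varphi_j$. Flowing for a time in $[0,Rr]$ changes $w1_B$ on a set of measure $O(Rr/\delta)$. Averaging along the flow and applying Cauchy–Schwarz gives
$$|J|^2\lesssim\Big|\mathbb E_{t,t'\in[0,Rr]}\int_BG(e^{(t-t')V}x)\overline{G(x)}\,dx\Big|+R^{-1}.$$

Partition the plane into $R^{-2}$-squares $Q$. Let $c_{j,Q}$ be the value of $c_j$ at the center of $Q$. For $x\in Q$ and $u=t-t'$,
$$\varphi_j(e^{uV}x)=\varphi_j(x)+uc_{j,Q}+O(r/R).$$
The error affects the value of $g_j$ only within distance $O(r/R)$ of $r\mathbb Z$. This occurs on a set of $x$ of measure $O(R^{-c})$. To see this, discard the set where $|\nabla\varphi_j|\le R^{-1/2}$ by (F1), and use $\varphi_j$ as a coordinate on each remaining $Q$.

For fixed $u$ and $Q$, apply $(\mathrm S_{n-1})$ with weight $1_Q$ and accuracy $R^{-5}$. It replaces each function $g_j(\cdot+uc_{j,Q})\overline{g_j}$ by its averages over intervals $I$ of a fixed length $1/R^*$.

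Expand $g_j|_I$ in a Fourier series. Let $\nu_{j,I}$ be the measure assigning to each frequency the squared modulus of its coefficient. Its mass is at most one. The average in question equals
$$\int e^{2\pi i\xi uc_{j,Q}}\,d\nu_{j,I}(\xi)+O(Rr/|I|).$$
With $Q\ni x$ and $I_j\ni\varphi_j(x)$, we conclude that
$$|J|^2\lesssim\int_B\int\Big|\mathbb E_{t\in[0,Rr]}e^{2\pi it\sum_{j<n}c_{j,Q}\xi_j}\Big|^2\prod_{j<n}d\nu_{j,I_j}(\xi_j)\,dx+R^{-c}.$$

Translation by $h$ changes the periodic extension of $g_j|_I$ by $O(|h|/r)$ in mean square. Therefore $\nu_{j,I}\{|r\xi|>N^3\}\lesssim N^{-3}$. Parseval's identity for the primitive of $g_1$ gives $\nu_{1,I}\{|r\xi|<N^{-3}\}\lesssim N^{-6}$. Finally, the squared average in $t$ is $O(N^{-4})$ unless $|\sum c_{j,Q}r\xi_j|\le N^2/R$.

Suppose $|J|>1/N$. Then a set of $(x,\xi)$ of measure $\gtrsim N^{-2}$ satisfies
$$|r\xi_1|\ge N^{-3},\qquad\Big|\sum_{j<n}c_j(x)\,r\xi_j\Big|\le2N^2/R.$$
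Choose one frequency for each pair $(j,I)$, independently, with a probability law dominating $\nu_{j,I}$. For some choice, these inequalities hold on a set of $x$ of measure $\gtrsim N^{-2}$. For $R=N^*$ large enough, this contradicts $(\mathrm T_{n-1})$ for equation (3). ∎

**Lemma 4.** Assume $(\mathrm S_n)$. Let $K\ge N$, $1/K\le\eta\le1$, $\delta\le1/K$ and $\delta'\le\delta/K^*$. Let $p$ be constant on $\delta$-squares. Partition the plane into equal dyadic squares $Q$ of side at least $1/K$, and let $U_j^Q:\mathbb R\to[-1,1]$.

Suppose that $|E|\ge1/N$, that $|a_j|\ge1/N$ on $E$, and that
$$\Big|\sum_ja_j(x)U_j^Q(\varphi_jx)-p(x)\Big|\le\eta\qquad(x\in E\cap Q).$$
Then at least half of the points $x\in E$ have the following property. For every $j$, with $Q\ni x$, the function $U_j^Q$ is within $\eta$ of $U_j^Q(\varphi_jx)$ on a fraction at least $N^{-3}$ of the $\delta'$-interval containing $\varphi_jx$.

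*Proof.* Round each $U_j^Q$ down to $\eta\mathbb Z$. For each $Q$ and each tuple $u$ of rounded values, let $g_j$ be the indicator of the set where the rounded $U_j^Q$ equals $u_j$. Let $w_{Q,u}$ be the indicator of the union of those $\delta$-squares in $Q$ that contain a point of $E$ with values $u$.

Fix $i$, and multiply $g_i$ by the indicator of $\{\mathbb E_{\delta'}g_i<N^{-3}\}$. There are $O(K^{n+2})$ pairs $(Q,u)$. By $(\mathrm S_n)$, the points that fail for the index $i$ have measure at most
$$\sum_{Q,u}\int_Bw_{Q,u}\prod_j(\mathbb E_{\delta'}g_j)\circ\varphi_j+K^{-2}.$$
Given $x$ and $(u_j)_{j\ne i}$, only $O(N)$ values of $u_i$ have $w_{Q,u}(x)=1$. The $i$-th factor is at most $N^{-3}$, and the other factors sum to at most one. So the total is $O(N^{-2})$. ∎

## 5. Approximately additive solutions are affine

Write $X\prec_MG$ if $X$ is covered by $M$ translates of $G$. Write $X\prec G$ when $M=N^*$. For $G\subset\mathbb R^2$, put $G^\omega=G+\{0\}\times[-\omega,\omega]$. The set $tG$ is the dilate of $G$ by $t$.

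Let $e^{-\log^2N}\le\kappa\le\eta\le1$. Call a compact symmetric set $G\subset[-N,N]^2$ *thin* if:

* it contains $[-\kappa,\kappa]\times[-\eta,\eta]$;
* $G+G\prec_NG$;
* each vertical section of $G$ is covered by $N$ intervals of length $\eta$.

**Lemma 5.** Assume (H), and put $c_j=V_n\varphi_j$. Either let $n=3$ and use the power regime, or assume $(\mathrm T_{n-1})$ and use the general regime. Let $G_j(y)$, $j<n$, be thin sets that are piecewise constant in $y$. Let $X\subset B$ have $|X|\ge1/N$, with $|\Delta|\ge1/N$ on $X$.

Suppose that each $x\in X$ comes with a set $S\subset[-1,1]$ of measure at least $1/N$, measurable functions $u_j$ on $S$, and a number $\ell$. Put $\gamma_j(s)=(c_j(x)s,u_j(s))$. Assume that for all $s,s'\in S$,
$$\gamma_j(s)-\gamma_j(s')\in G_j(\varphi_jx),\qquad\Big|\sum_{j<n}a_j(x)\big(u_j(s)-u_j(s')\big)-\ell(s-s')\Big|\le N\eta.\tag{4}$$
Then, for a large set of $x$, the function $u_1$ is within $O^*(\eta^{1/2})$ of an affine function on a large subset of $S$.

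*Proof.* Abbreviate $G_j=G_j(\varphi_jx)$. We start with three observations.

**(a)** If $S'\subset S$ has measure at least $N^{-2}/4$, then
$$G_j\prec_{N_1}\big(\gamma_j(S')-\gamma_j(S')\big)^{2\eta},$$
where $N_1\ge N^3$ is a fixed power of $N$. Indeed, $\gamma_j(S')^\eta$ has area at least $\eta N^{-C}$, and its sum with $G_j$ has area at most $N^C\eta$. Apply (F4).

**(b)** For $t\in[0,1]$ and $|z|\le2$, put
$$S_{t,z}=\{s\in S:ts+z\in S\},\qquad v_j(s)=u_j(ts+z)-tu_j(s).$$
Then $\int|S_{t,z}|\,dz=|S|^2$. For $s,s'\in S_{t,z}$,
$$\big(0,v_j(s)-v_j(s')\big)=\big[\gamma_j(ts+z)-\gamma_j(ts'+z)\big]-t\big[\gamma_j(s)-\gamma_j(s')\big]\in G_j+tG_j.\tag{5}$$
Moreover, the terms involving $\ell$ cancel, so $|\sum_ja_j(x)(v_j(s)-v_j(s'))|\le2N\eta$.

**(c)** Let $\omega\ge\eta$. Suppose $tG_1\prec G_1^\omega$ for a large set of $t\in[0,1]$. Then $u_1$ is within $\omega$ of an affine function on a large set.

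Indeed, by (5), $v_1$ takes values in $N^*$ intervals of length $\omega$. By Cauchy–Schwarz, $|v_1(s)-v_1(s')|\le\omega$ for a large set of $(t,z,s,s')$. We may assume $|s-s'|\ge1/N^*$. Fix $s$, $s'$ and $\sigma=ts'+z$. For a large set of $t$,
$$\big|u_1(\sigma+t(s-s'))-u_1(\sigma)-t(u_1(s)-u_1(s'))\big|\le\omega,$$
which proves (c).

### The general regime

Call $t\in[0,1]$ *$\omega$-good at $x$* if $tG_j\prec_{N_1}G_j^\omega$ for all $j<n$. The key point is that covering numbers improve themselves.

*Claim.* Fix $t\in[0,1]$, $\omega\ge\eta$ and $M\ge N$. For $x\in X$ outside a set of measure $N^{-3}$, if $tG_j\prec_MG_j^\omega$ for all $j<n$, then $t$ is $M^*\omega$-good at $x$.

To prove this, consider each $y$ with $tG_j(y)\prec_MG_j(y)^\omega$. The vertical section of $G_j(y)+tG_j(y)$ over $0$ is covered by $M^C$ intervals of length $\omega$. List their midpoints. These lists depend on $y$, but not otherwise on $x$.

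Choose $z$ such that $S'=S_{t,z}$ has measure at least $N^{-2}/4$. By (b) and (T′), outside the exceptional set we have $|v_j(s)-v_j(s')|\le M^*\omega$ for all $s,s'\in S'$. By (5),
$$t\big(\gamma_j(S')-\gamma_j(S')\big)\subset G_j^{M^*\omega}.$$
Observation (a) now proves the claim. Note that $N_1$ does not depend on $M$.

The numbers $0$ and $1/2$ are $\eta$-good at every $x$. For $1/2$, use $|G+\frac12G|\le|G+G+G|\le N^2|G|$ and (F4). Also, if $t_1,t_2,t_3$ are $\omega$-good, then
$$(t_1+t_3t_2)G_j\prec_{NN_1^3}G_j^{3\omega}.$$

Let $\theta_k=2^{-2^k}$ and $\mathcal D_k=\theta_k\mathbb Z\cap[0,1)$. Each element of $\mathcal D_{k+1}$ is uniquely $t_1+\theta_kt_2$ with $t_1,t_2\in\mathcal D_k$. Also $\theta_{k+1}=\theta_k^2$. Put $\omega_0=\eta$ and $\omega_{k+1}=3(NN_1^3)^*\omega_k$.

Let $b_k$ be the average over $t\in\mathcal D_k$ of the measure of the set of $x\in X$ where $t$ is not $\omega_k$-good. Let $b_k'$ be that measure for $t=\theta_k$. Then $b_0=b_0'=0$, and the claim gives
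$$b'_{k+1}\le b'_k+N^{-3},\qquad b_{k+1}\le2b_k+b_k'+N^{-3}.$$

Stop at the first $k$ with $\theta_k\le\kappa/N$. Then $2^k\lesssim\log^2N$. Hence $b_k\le N^{-2}$ and $\omega_k=(N^*)^k\eta\lessapprox\eta$. This is the only source of the $\log\log$ loss.

So for most $x\in X$, at least half of $\mathcal D_k$ is $\omega_k$-good. Since $t'G_1\subset G_1$ for $0\le t'\le\theta_k$, observation (c) applies.

### The power regime, $n=3$

Set
$$T_x=\begin{pmatrix}c_2/c_1&0\\ \ell/(a_2c_1)&-a_1/a_2\end{pmatrix}.$$
By (4) and (a), $T_xG_1\prec G_2$ and $T_x^{-1}G_2\prec G_1$.

Use the coordinates $(y_1,y_2)=(\varphi_1,\varphi_2)$. Consider the meromorphic functions
$$\partial_{y_1}\partial_{y_2}\log|c_2/c_1|,\qquad\partial_{y_1}\partial_{y_2}\log|a_1/a_2|.$$
The first is nonzero because (2) fails. The second is nonzero because otherwise there would be a nonzero solution with $f_3=0$, contrary to (H). Refine $X$ to lie in a coordinate square on which both functions, and $\Delta$, have modulus at least $1/N^*$.

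By Cauchy–Schwarz, a large set of coordinate rectangles have all four corners in $X$ and sides at least $1/N^*$. So a large set of values $y_1$ each have a large set of such rectangles. Fix such a $y_1$, parametrize its rectangles by $\zeta=(y_1',y_2,y_2')$, and put $G=G_1(y_1)$. We prove the conclusion for every $x\in X$ with $\varphi_1x=y_1$. As $y_1$ varies, these points form a large set.

Call a lower triangular matrix $T\lessapprox1$ a *multiplier* if $TG\prec G$. Sums, differences and products of boundedly many multipliers are multipliers. So is the inverse of a multiplier whose diagonal entries have modulus at least $1/N^*$. Indeed, then $|G+TG|\lessapprox|TG|$, and (F4) gives $G\prec TG$.

Each rectangle gives the multiplier
$$W(\zeta)=T_{(y_1,y_2')}^{-1}T_{(y_1',y_2')}T_{(y_1',y_2)}^{-1}T_{(y_1,y_2)}.$$
Let $t(\zeta)$ and $\chi(\zeta)$ be its diagonal entries. Their logarithmic derivatives in $y_2'$ are the integrals, from $y_1$ to $y_1'$, of the two mixed derivatives above. So both entries have distributions with density $O^*(1)$. In particular, the range $\mathcal T$ of $t$ is large.

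Fix $\tau\in[0,1]$. For random $\zeta$ and a random shift $b\in[-N^*,N^*]$, the probability that $\tau t(\zeta)+b\in\mathcal T$ is at least $1/N^*$. By Cauchy–Schwarz, a large set of pairs $(\zeta_3,\zeta_4)$ admit $\zeta_1,\zeta_2$ with
$$t(\zeta_1)-t(\zeta_2)=\tau\big(t(\zeta_3)-t(\zeta_4)\big).$$
By the density bounds, we can also arrange that both diagonal entries of $W(\zeta_3)-W(\zeta_4)$ have modulus at least $1/N^*$. Then
$$T(\tau)=\big(W(\zeta_1)-W(\zeta_2)\big)\big(W(\zeta_3)-W(\zeta_4)\big)^{-1}$$
is a multiplier with top row $(\tau,0)$. The constants are uniform in $\tau$. For $\tau=1$, choose $T(1)=I$.

Whenever $\tau,\tau',\tau+\tau'\in[0,1]$, the matrix $T(\tau+\tau')-T(\tau)-T(\tau')$ is a multiplier with zero top row. Let $(\beta,\mu)$ be its bottom row. By thinness, $\beta c_1s+\mu u_1(s)$ takes values on $S$ in $N^*$ intervals of length $\eta$.

If $|\mu|\ge\eta^{1/2}$ for some $\tau,\tau'$, the conclusion follows by pigeonholing. Otherwise, since $S$ is large, we always have $\beta,\mu\lessapprox\eta^{1/2}$.

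In that case, the bounded function $D(\tau)=T(\tau)-\tau I$ is additive up to $O^*(\eta^{1/2})$, and $D(1)=0$. It follows that
$$2D(\tau)=D(2\tau\bmod1)+O^*(\eta^{1/2}).$$
Taking suprema gives $D\lessapprox\eta^{1/2}$. The top row of $D$ is zero, so $\tau G\prec G^\omega$ for all $\tau\in[0,1]$, with $\omega=N^*\eta^{1/2}$. Apply (c). ∎

## 6. Local polynomial approximation

In §§6–7 assume $n\ge3$, (H), $(\mathrm S_n)$ and $(\mathrm T_{n-1})$. Use the power regime if $n=3$, and the general regime otherwise.

**Proposition 6.** Let $K$ be a power of two with $N\le K\le\exp(\log^{3/2}N)$, and let $\delta\le1/K^*$. Let $|g_j|\le1$. Let $p$ be a polynomial of degree at most $m$ on each $\delta$-square. Suppose $|E|\ge1/N$ and
$$\Big|\sum_ja_j\,g_j\circ\varphi_j-p\Big|\le1/K\quad\text{on }E.$$
Then there are functions $q_j\lessapprox1$, polynomial of degree at most $m$ on each $\delta$-interval, such that on a large subset of $E$,
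$$(g_j-q_j)\circ\varphi_j\lessapprox K^{-1/2}\quad\text{for all }j.$$
The implicit constants do not depend on $K$ or $\delta$.

*Proof.* Put $\eta=1/K$. Refine so that $|\Delta|\ge1/N^*$ on $E$, and so that $E$ is large in every $\delta$-square it meets. By (F2), $p\lessapprox1$ and $\nabla p\lessapprox1/\delta$ on these squares.

**Step 1: discretization.** The function $p$ varies by $O^*(\eta)$ on $\eta\delta$-squares. Apply Lemma 4 at that scale, then the list bound in degree zero, and pigeonhole.

After refining $E$ and changing $g_j\circ\varphi_j$ by $O^*(\eta)$ on it, we may assume that each $g_j$ is constant on $\kappa\delta$-intervals. Here $\kappa=1/K^*$ is dyadic. The losses do not depend on $\kappa$, so we may take $\kappa\le\eta/N^*$. We may also assume $\delta\le1/(1/\kappa)^*$. The equation now holds up to $O^*(\eta)$.

Steps 2 and 3 are carried out for each index in turn. We describe them for the index $1$, with $g=g_1$, $V=V_n$ and $c_j=V\varphi_j$.

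Both steps use the following refinement. First discard the $\kappa\delta$-intervals $J$ with $|E\cap\varphi_1^{-1}J|<c|E||J|$, and let $Y$ be the union of the others. Suppose that for a large set of $x\in E$ we find a $\delta$-interval within $O(\delta)$ of $\varphi_1(x)$, together with a large subset of it made of $\kappa\delta$-intervals of $Y$. Keep one such subset for each $\delta$-interval that occurs. Their union is a large subset of $Y$, so its preimage in $E$ is large.

**Step 2: thin graphs.** By (F3), $S_x$ is large for a large set of $x\in E$. Take $1/N^*$-separated points $h_0,\dots,h_{m+1}\in S_x$. Let $Q$ be the $\kappa^2$-square containing $x$, and let $c_{j,Q}$ be the value of $c_j$ at its center.

The numbers $\varphi_j(e^{\delta h_iV}x)$ and $\varphi_j(x)+\delta h_ic_{j,Q}$ differ by $O(\kappa^2\delta)$. They lie in the same $\kappa\delta$-interval, except on a set of $(x,h)$ of measure $O^*(\kappa)$, which we discard. Set
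$$U_j^Q(y)=\sum_{i=0}^{m+1}\frac{g_j(y+\delta h_ic_{j,Q})}{\prod_{k\ne i}(h_i-h_k)}.$$
This divided difference annihilates polynomials of degree at most $m$. Hence
$$\sum_ja_j(x)U_j^Q(\varphi_jx)\lessapprox\eta.$$

For fixed $h$, divide by $N^*$ and apply Lemma 4 with $p=0$, taking $\delta'$ there to be our $\delta$. For a large set of $(x,h,\sigma)$ with $|\sigma|\le1$, we obtain
$$U_1^Q(\varphi_1x+\delta\sigma)-U_1^Q(\varphi_1x)\lessapprox\eta.$$

Fix $x$ from a large set, and fix suitable $h_0,\dots,h_m$. Rescale the line so that the $\delta$-interval containing $\varphi_1x$ becomes $[0,1)$, and call the new variable $H$. Now vary $h_{m+1}$. Lagrange interpolation gives, for a large set of $\sigma$, a polynomial $p_\sigma$ of degree at most $m$ and a large set $A_\sigma\subset Y$ with
$$g(H+\sigma)-g(H)=p_\sigma(H)+O^*(\eta)\qquad(H\in A_\sigma).\tag{6}$$
The coefficients of $p_\sigma$ are $O^*(1)$.

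Apply Cauchy–Schwarz to the sets $A_\sigma\times(A_\sigma+\sigma)$. For a large set of pairs $(\sigma,\tau)$, both $A_\sigma\cap A_\tau$ and $(A_\sigma+\sigma)\cap(A_\tau+\tau)$ are large. Fix $d=\sigma-\tau$ with $|d|\ge1/N^*$, retaining a large set of $\tau$.

By (6), each of the two polynomials
$$p_{\tau+d}(H)-p_\tau(H+d),\qquad(p_{\tau+d}-p_\tau)(H-\tau)$$
approximates $g(H+d)-g(H)$ on a large set. By the list bound, for a large set of $\tau$ they are within $O^*(\eta)$ of fixed polynomials $r$ and $\tilde r$, respectively. Subtracting gives
$$p_\tau(H+d)-p_\tau(H)=\tilde r(H+\tau)-r(H)+O^*(\eta).$$

Choose $q$ and $\tilde q$ of degree at most $m+1$, with coefficients $O^*(1)$, whose differences with step $d$ are $r$ and $\tilde r$. Then
$$p_\tau(H)=\tilde q(H+\tau)-q(H)+b(\tau)+O^*(\eta)$$
for some constant $b(\tau)$. Consequently
$$(g-\tilde q)(H+\tau)-(g-q)(H)=b(\tau)+O^*(\eta)\qquad(H\in A_\tau).$$

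Round the graph of $g-q$ over $Y\cap[-C,C]$ to the lattice $\kappa\mathbb Z\times\eta\mathbb Z$, with one point per column. Do the same for the graph of $g-\tilde q$ over $[-C,C]$. Take a maximal $3\kappa$-separated set of the retained $\tau$. It gives $\kappa^{-2}/N^*$ pairs of lattice points having only $N^*/\kappa$ differences.

By (F4), the first graph contains a set $\mathcal A$ with
$$|\mathcal A|\ge1/(N^*\kappa),\qquad|3\mathcal A-3\mathcal A|\lessapprox1/\kappa.$$
We may take $\mathcal A$ to lie over one unit interval. Put
$$G=\mathcal A-\mathcal A+[-4\kappa,4\kappa]\times[-4\eta,4\eta].$$

This set is thin, with parameter $N^*$ in place of $N$. The covering property follows from (F4). Each column of $\mathcal A-\mathcal A$ has $O^*(1)$ points, because the translates of the graph $\mathcal A$ by those points are disjoint subsets of $2\mathcal A-\mathcal A$.

Refine $E$ as described above, and repeat for the other indices. We obtain piecewise polynomials $q_j$ of degree at most $m+1$, and thin sets $G_j(y)$ that are constant on $\delta$-intervals.

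**Step 3: affine graphs.** For a large set of $x\in E$, the set $S_x$ is large. On it put
$$u_j(s)=(g_j-q_j)\big(\varphi_j(e^{\delta sV}x)\big).$$
The first condition in (4) holds by Step 2.

Since $g_n\circ\varphi_n$ is constant along the flow,
$$\sum_{j<n}a_j(x)u_j(s)=\pi(s)+O^*(\eta)$$
for a polynomial $\pi$ of degree at most $m+1$. Choose $|d|\ge1/N^*$ such that $S_x\cap(S_x-d)$ is large. By thinness, $\pi(s+d)-\pi(s)$ takes values in $N^*$ intervals of length $\eta$ on that set. By (F2), it is constant up to $O^*(\eta)$. Hence $\pi$ is affine up to $O^*(\eta)$, which is the second condition in (4).

The upper bound on $K$ ensures $\kappa\ge e^{-\log^2N}$. So Lemma 5 applies, with $N^*$ in place of $N$. The resulting affine functions have coefficients $O^*(1)$ by (F2). Absorb them into $q_1$, refine, and repeat for the other indices. Now $(g_j-q_j)\circ\varphi_j\lessapprox\eta^{1/2}$ on $E$.

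**Step 4: the top degree.** Discard the cells in which $E$ has measure less than $\delta^2/N^*$. In a remaining cell, let $\beta_j$ be the coefficient of $H^{m+1}$ in $q_j$. Since $\deg p\le m$, (F2) gives
$$\sum_ja_j(x)\beta_j\,(d\varphi_j(x)h)^{m+1}\lessapprox\eta^{1/2}\qquad(|h|\le1).$$
Differentiate in $h$ along the $n-1$ vectors $V_i(x)$, $i\ne j$. This isolates the $j$-th term and gives $\beta_j\lessapprox\eta^{1/2}$. So the terms of degree $m+1$ may be deleted. ∎

## 7. From smoothing to sublevel sets

**Proposition 7.** Under the assumptions of §6, (T) holds.

*Proof.* Suppose (1) holds. Discard at most half of $E$ so that $|\Delta|\ge N^{-C}$ on it. Choose a large power of two $R=N^*$, and put $K=R^{2m+4}$. Then choose a sufficiently small dyadic $\delta_0=1/K^*$. Set
$$\delta_k=\delta_0R^{-k},\qquad\eta_k=2R^{-k(m+1)}.$$
Let $k_1$ be the least integer with $R^{-k_1}\le\delta_0^{m+1}$, and take $\varepsilon=\eta_{k_1}/(2K)$. Then $\varepsilon\ge1/N^*$ and $k_1\lesssim\log(1/\delta_0)=o(N)$. Implicit constants below do not depend on $R$, $\delta_0$ or $k$.

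We construct sets $E_k\subset E$, for $0\le k\le k_1$, with $|E\setminus E_k|\le Ck/N^2$. For each $j$ and each $\delta_k$-interval we also construct a list of polynomials of degree at most $m$, with these properties:

1. Each list has at most $N_2$ members, where $N_2$ is a fixed power of $N$ determined below.
2. Their coefficients, in the unscaled variable, are at most $kR\delta_0^{-m}$ in modulus.
3. For $x\in E_k$ and each $j$, some $P$ in the list at $\varphi_jx$ satisfies $|(f_j-P)(\varphi_jx)|\le\eta_k$.

For $k=0$, use the zero polynomial.

By property 2, for listed $P_j$ the sum $\sum a_jP_j\circ\varphi_j$ differs on a $\delta_k$-square from its Taylor polynomial of degree $m$ by
$$O\big(kR\delta_0^{-m}\delta_k^{m+1}\big)=O(kR\delta_0\eta_k),\tag{7}$$
which is at most $\eta_k/(2K)$.

**Improving the approximation.** Let $E'\subset E_k$ have measure at least $N^{-2}$. By pigeonholing, select one polynomial $P_j$ in each list and one cell in each square. Put $g_j=(f_j-P_j)/\eta_k$ where this has modulus at most one, and $g_j=0$ elsewhere.

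By (7), Proposition 6 applies. On a large subset of $E'$, it gives
$$(f_j-P_j-\eta_kq_j)\circ\varphi_j\lessapprox\omega,\qquad\omega:=\eta_kK^{-1/2}.$$
The coefficients of $\eta_kq_j$ are $O^*(\eta_k\delta_k^{-m})$, which is at most $R\delta_0^{-m}$. So property 2 holds with $k+1$, and the bound (7) remains valid for the new polynomials with $k+1$ in place of the factor $k$.

Remove this large subset and repeat. We obtain new lists, of size at most $M=N^*$, which give accuracy $O^*(\omega)$ on all of $E_k$ except a set of measure $N^{-2}$. Assign to each covered point $x$ an approximating tuple $(P_j^x)$.

**Shortening the lists.** Discard $x$ if the points in its $\delta_k$-cell with the same tuple have measure less than $N^{-2}M^{-n}\delta_k^2$. This costs $O(N^{-2})$. For each remaining $x$, (F2) and (7) give
$$\sum_ja_jP_j^x\circ\varphi_j\lessapprox\omega\quad\text{throughout the square of }x.$$

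Let $x'\in E$ lie in the same cell as $x$ and on the same $V_n$-trajectory. Put $v_j=(f_j-P_j^x)(\varphi_jx')$. Since $\varphi_nx'=\varphi_nx$, we have $v_n\lessapprox\omega$. Therefore
$$\sum_{j<n}a_j(x')v_j\lessapprox\omega.$$
Each $v_j$ belongs to a list of $M$ numbers determined by $\varphi_j(x')$. By (T′), $v_1\lessapprox\omega$ unless $x'$ lies in a fixed set $Z$ of measure at most $N^{-2}$.

Apply (F3) to $E\setminus Z$, with $\theta=N^{-2}$. After discarding a further set of $x$ of measure $O(N^{-2})$, the polynomial $P_1^x$ approximates $f_1$ to within $O^*(\omega)$ on a fraction $N^{-C}$ of its interval. This fraction does not depend on $M$ or $N_2$.

The list bound therefore shortens each list to a fixed size $N_2=N^C$, while keeping accuracy $O^*(\omega)$. Do the same for every index.

Since $\omega=\eta_{k+1}/R$, the accuracy is at most $\eta_{k+1}$ when $R=N^*$ is large enough. Restrict the lists to $\delta_{k+1}$-intervals. This completes the construction.

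**The contradiction.** At $k=k_1$ we still have $|E_k|\ge1/(4N)$. So some tuple $(P_j)$ approximates $(f_j)$ to within $\eta_k$ on a subset of $E$ that is large in some $\delta_k$-square. By (F2) and (7), the derivatives of $\sum a_jP_j\circ\varphi_j$ of order at most $m$ are
$$O^*(\eta_k\delta_k^{-m})=O^*(\delta_0)$$
on that square. Lemma 1 gives $P_j\circ\varphi_j\lessapprox\delta_0$ on the subset, for every $j$. This contradicts $\max_j|f_j\circ\varphi_j|\ge1$. ∎

*Proof of Theorems A and C.* Corollary 2 gives $(\mathrm T_1)$ and $(\mathrm T_2)$. Propositions 3 and 7 then give, in the power regime and in this order,
$$(\mathrm S_1),\quad(\mathrm S_2),\quad(\mathrm S_3),\quad(\mathrm T_3),\quad(\mathrm S_4).$$
Corollary 2 also covers the 3-webs that do not have rank zero. This proves Theorem A(1).

Continuing to alternate Propositions 7 and 3 in the general regime gives $(\mathrm T_n)$ and $(\mathrm S_n)$ for every $n$. This proves Theorem A(2).

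For Theorem C, approximate $\psi$ by a function constant on $\delta$-squares, with $\delta\approx\lambda^{-1/4}$. Apply $(\mathrm S_n)$ with $\delta'\approx\lambda^{-1/2}$. The spectral gap gives $g_1$ a primitive that is $O(1/\lambda)$, so $\mathbb E_{\delta'}g_1=O(\lambda^{-1/2})$. The stated bounds follow. ∎

## References

1. M. Christ, *A three term sublevel set inequality*, arXiv:2204.04346.
2. M. Christ, *On trilinear oscillatory integral inequalities and related topics*, arXiv:2007.12753.
3. M. Christ, *On implicitly oscillatory quadrilinear integrals*, arXiv:2204.03780.
4. B. Krause, M. Mirek, S. Peluse, J. Wright, *Polynomial progressions in topological fields*, arXiv:2210.00670.
5. D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, *The multilinear circle method and a question of Bergelson*, arXiv:2411.09478.
6. J. F. Ritt, *Differential Algebra*, AMS Colloquium Publications 33, 1950, Chapters VIII–IX.
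7. T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
8. Yu. A. Brudnyi, M. I. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR-Izv. 7 (1973), 345–356.
9. J. Bourgain, N. Katz, T. Tao, *A sum-product estimate in finite fields, and applications*, Geom. Funct. Anal. 14 (2004), 27–57.
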